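\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\V}{\mathcal V}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\rem}{\mathrm{rem}}
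\newcommand{\jb}[1]{\langle #1\rangle}

\title{Linear Stability and Inviscid Damping of Non-monotone Stratified Shear Flows for the 2D Boussinesq Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the inviscid Boussinesq equations on $\T^2$, linearized at a stably stratified shear flow $(U(y),0)$ with Richardson number above $1/4$. With no further condition on $U$, we show that every smooth perturbation is a superposition of neutral internal waves plus a part that tends to zero in $L^2$. When the critical points of $U$ are nondegenerate, we determine the rate. If all of them are global extrema, as for the Kolmogorov flow, then the density and the horizontal velocity decay like $t^{-1/2}$ and the vertical velocity like $t^{-1}$. Both rates are optimal, and the second is slower than the rate $t^{-3/2}$ of monotone flows. If one of them is not a global extremum, no algebraic rate holds in any Sobolev space. The proof combines a positive conserved energy, obtained by taking half a material derivative, with terminal-time-dependent pseudodifferential weights adapted to the critical points.
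\end{abstract}

\section{Introduction}

An ideal fluid with small density variations under gravity is described by the Boussinesq equations
\begin{equation}\label{Bouss}
\begin{cases}
\partial_t u+u\cdot\nabla u+\nabla p=-\widetilde\rho\,e_2,\qquad \nabla\cdot u=0,\\
\partial_t\widetilde\rho+u\cdot\nabla\widetilde\rho=0.
\end{cases}
\end{equation}
Every stratified shear flow
\[u_E=(U(y),0),\qquad \widetilde\rho_E=\widetilde\rho_E(y),\qquad \widetilde\rho_E'=-N(y)^2,\]
is a steady state. We take $U$ and the buoyancy frequency $N$ to be smooth functions on $\T=\R/2\pi\mathbb Z$. Periodic perturbations $v=(-\partial_y\psi,\partial_x\psi)$ and $\rho$ satisfy, at the linear level,
\begin{equation}\label{lin}
\begin{cases}
\partial_t\omega+U\partial_x\omega-U''\partial_x\psi=-\partial_x\rho,\qquad \Delta\psi=\omega,\\
\partial_t\rho+U\partial_x\rho=N^2\partial_x\psi
\end{cases}
\qquad\text{on }\T^2.
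\end{equation}

Miles \cite{Miles} and Howard \cite{Howard} proved that there is no growing normal mode when the Richardson number $N^2/U'^2$ exceeds $1/4$, that is, when
\begin{equation}\label{MH}
N(y)>\tfrac12|U'(y)|\qquad\text{for all }y.
\end{equation}
Howard's proof applies to profiles of any shape. It does not say whether solutions stay bounded, or whether they decay.

These questions have been answered for several monotone flows. For the Couette flow on $\T\times\R$ under \eqref{MH}, Hartman \cite{Hartman} predicted the rate $t^{-1/2}$ for $\rho$ and $v_1$ and the rate $t^{-3/2}$ for $v_2$. Yang--Lin \cite{YL} gave a proof. Bianchini--Coti Zelati--Dolce \cite{BCD} treated flows close to Couette, with a small loss in the exponents, and Bedrossian--Bianchini--Coti Zelati--Dolce \cite{BBCD} obtained a long-time nonlinear result near Couette. Coti Zelati--Nualart \cite{CN} studied the Couette flow in a channel, where two sequences of neutral eigenvalues are present. Enciso--Nualart \cite{EN} proved damping for a class of strictly monotone flows in a channel under structural and spectral hypotheses, also allowing Richardson numbers below $1/4$.

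For a homogeneous fluid, the theory extends to flows with critical points. Bouchet--Morita \cite{BM} found that vorticity is depleted at stationary streamlines, so that the velocity decays as fast as in the monotone case. This was proved by Wei--Zhang--Zhao \cite{WZZ1,WZZ2} and Ionescu--Iyer--Jia \cite{IIJ}. Optimal pointwise bounds for spectrally stable periodic flows with two nondegenerate critical points were recently obtained by Beekie--Chen--Jia \cite{BCJ}.

To our knowledge, no damping result is available for a stratified flow with a critical point. This leaves out jets, all periodic profiles, and in particular the stratified Kolmogorov flow \cite{BY}. The difficulty is that the Taylor--Goldstein equation contains the term $N^2/(U-c)^2$, which has a pole of order four when $c$ is a critical value. Moreover, an extremum of $U$ guides infinitely many internal waves \cite{BDZ}, whose speeds accumulate at the continuous spectrum.

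In this paper we solve this problem on $\T^2$. Our starting point is an idea of Li--Zhang--Zhao \cite{LZZ}, who studied compressible flows near monotone shears. To estimate a solution at a time $s$, they weight a pseudodifferential energy by a monotone function of the frequency, translated by a multiple of $t-s$. The time derivative of the weight absorbs its own commutator errors, and a comparison of $t=0$ with $t=s$ gives rates without loss. In \cite{LZZ} the frequency drifts at a speed bounded from below because $\inf U'>0$. We shall find a replacement for the frequency that keeps this property at a critical point.

\subsection{Main result}

Let $\Sigma=[U_{\min},U_{\max}]$ be the range of $U$. By a \emph{neutral wave} we mean a smooth solution of \eqref{lin} of the form $e^{ik(x-ct)}$ times a function of $y$, with $k\ne0$ and $c\in\R\setminus\Sigma$. The $x$-averages are conserved. We therefore consider smooth data with zero $x$-average, and set
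\[\N_{in}=\|\omega_{in}\|_{H^{s_0}(\T^2)}+\|\rho_{in}\|_{H^{s_0}(\T^2)},\]
where $s_0$ is a sufficiently large fixed integer. Our first result holds for every profile.

\begin{theorem}\label{thm1}
Assume \eqref{MH}. Every solution of \eqref{lin} with data as above has a unique decomposition
\[(v,\rho)=(v^{\osc},\rho^{\osc})+(v^{\dec},\rho^{\dec}),\]
in which the first term is a series of neutral waves converging in $L^2(\T^2)$ uniformly in $t$, and
\[\lim_{t\to\infty}\|(v^{\dec},\rho^{\dec})(t)\|_{L^2}=0.\]
Both terms are bounded in $L^2$ by $C\N_{in}$ for all $t\ge0$, where $C$ depends only on $U$ and $N$.
\end{theorem}

The second result identifies the rate of convergence.

\begin{theorem}\label{thm2}
Assume \eqref{MH}, and assume that all critical points of $U$ are nondegenerate.
\begin{enumerate}
\item[\rm(a)] If every critical point of $U$ is a global extremum, then for all $t\ge0$,
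\begin{align}
\|v_1^{\dec}(t)\|_{L^2}+\|\rho^{\dec}(t)\|_{L^2}&\le C\N_{in}\jb{t}^{-1/2},\label{rate1}\\
\|v_2^{\dec}(t)\|_{L^2}&\le C\N_{in}\jb{t}^{-1}.\label{rate2}
\end{align}
\item[\rm(b)] Under the hypothesis of {\rm(a)}, for every $k\ne0$ the speeds of the neutral waves accumulate at both ends of $\Sigma$, and there are smooth data with $x$-frequencies $\pm k$ such that
\[\limsup_{t\to\infty}t^{1/2}\|(v_1^{\dec},\rho^{\dec})(t)\|_{L^2}>0,\qquad \limsup_{t\to\infty}t\,\|v_2^{\dec}(t)\|_{L^2}>0.\]
\item[\rm(c)] If some critical point is not a global extremum, then there are no $s,\alpha,C>0$ such that $\|v_2^{\dec}(t)\|_{L^2}\le C\jb t^{-\alpha}\|(\omega_{in},\rho_{in})\|_{H^s}$ for all smooth data and all $t\ge0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Parts (a) and (b) cover the Kolmogorov flows $U=\sin(my)$ with $N>m/2$. They also cover every profile with exactly two nondegenerate critical points, which is the class considered in \cite{BCJ} for a homogeneous fluid. In contrast with that case, no spectral hypothesis is needed, and the critical points do slow down the damping: $v_2$ loses half a power of $t$. We have not optimized $s_0$, and we do not treat walls or the nonlinear problem.
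\end{remark}

\subsection{Strategy of the proof}

There are three ingredients: a positive energy, an escape function near the critical points, and a terminal-time-dependent weight built from it.

\subsubsection{Reformulation and the basic energy}

Fix a mode $k\ge1$, let $\tau=kt$, and let $\D=\partial_\tau+iU$. Howard's proof multiplies the vertical displacement $\xi$ by $(U-c)^{1/2}$. We read this substitution in the time domain as $H=\D^{1/2}\xi$. Up to a rapidly decaying source, the new unknown conserves
\[E=\frac12\int_\T\Big(|\partial_yH|^2+k^2|H|^2+\big(N^2-\tfrac14U'^2\big)|\D^{-1}H|^2\Big)dy,\]
and evolves by a unitary group $e^{-i\tau\A}$. An elementary ODE estimate shows that $\A$ has absolutely continuous spectrum on $\Sigma$. This gives Theorem \ref{thm1}.

\subsubsection{An escape function at the critical points}

To leading order, $\A$ has two branches with symbols $U(y)\pm n(y)/|\eta|$, where $n^2=N^2-U'^2/4$. Near a minimum they look like $y^2\pm1/|\eta|$. These are the repulsive and attractive Coulomb Hamiltonians, with position and momentum exchanged. The neutral waves play the role of bound states. The rate $t^{-1}$ comes from a jump of the spectral density at the threshold, a phenomenon established for attractive Schr\"odinger operators by Fournais--Skibsted \cite{FS}; see also \cite{HT}.

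As in the low-energy analysis of Bony--H\"afner \cite{BH}, we work dyadically in the distance $\delta$ to the threshold. In place of the frequency we use the symbol
\[b_\delta=-U'(y)\,\eta\,\frac{\delta\jb\eta}{1+\delta\jb\eta}.\]
At distance $\delta$ from the threshold, $b_\delta$ increases along both branches at a rate at least comparable to $\delta$. Its last factor makes all higher commutators of the same size as the first.

\subsubsection{Terminal-time-dependent weighted energies}

For a terminal time $s$ we weight $E$ by a decreasing function of $\op(b_\delta)+\kappa\delta(s-\tau)/2$, where $\kappa>0$ is small. The resulting energy is non-increasing. This yields the decay $\delta\jb{\delta\tau}^{-j}$ in $H^{-j}$ for $j=1,2$. We then undo the half derivative and sum over $\delta$.

The abstract form of this step is a minimal velocity estimate in Mourre theory \cite{Mourre}, of the kind proved by Hunziker--Sigal--Soffer \cite{HSS}. Conjugate operators were applied to monotone homogeneous flows by Grenier--Nguyen--Rousset--Soffer \cite{GNRS}. We give a proof in the manner of \cite{LZZ}, since we need constants that are uniform in $\delta$ and polynomial in $k$.

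\subsection{Outline of the paper}

Section \ref{sec2} collects facts on pseudodifferential operators and on fractional powers of $\D$. Section \ref{sec3} constructs the basic energy. Section \ref{sec4} proves the stationary and commutator estimates for $\A$. The weighted energies are treated in Section \ref{sec5}, and the main theorems are proved in Section \ref{sec6}.

\subsection{Notations}

Since the data are real, it suffices to study one mode $k\ge1$ at a time.
\begin{itemize}
\item $\jb x=\sqrt{1+x^2}$ and $\Lambda=(k^2-\partial_y^2)^{1/2}$. A prime denotes $\partial_y$ on functions of $y$.
\item $\|\cdot\|$ is the norm of $L^2(\T)$ or the operator norm on it. The $H^s$ norms in $y$ do not depend on $k$.
\item $C$ denotes constants independent of $k$, $\delta$, the time and the data.
\item \emph{$A\lesssim B$ and $A=O(B)$ mean $|A|\le Ck^CB$.} Thus $\kappa\gtrsim1$ means $\kappa\ge C^{-1}k^{-C}$. The powers of $k$ are paid for by $s_0$.
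\item $\ad_BT=[B,T]$, $\re T=\frac12(T+T^*)$, and $\one_I(K)$ is the spectral projection of $K$ on $I$.
\end{itemize}

\section{Preliminaries}\label{sec2}

\subsection{Pseudodifferential operators}

Let $S^m$ be the class of scalar or $2\times2$ matrix symbols on $\T\times\R$ with $|\partial_y^j\partial_\eta^la|\lesssim\jb\eta^{m-l}$ for all $j,l$. Let $\op(a)$ be the Weyl quantization, acting on periodic functions, and let $\Psi^m=\op(S^m)$. In formulas, $\Psi^m$ stands for an element of this class. Note that $\Lambda^s\in\Psi^s$ and $\Lambda^{-1}=\jb{\partial_y}^{-1}+\Psi^{-3}$.

We use the standard calculus \cite{Hormander,Zworski}. Operators in $\Psi^m$ map $H^s$ to $H^{s-m}$ with norm $\lesssim1$, and Hermitian symbols give symmetric operators. For $a\in S^m$, $b\in S^{m'}$ and $\{a,b\}=\partial_\eta a\,\partial_yb-\partial_ya\,\partial_\eta b$,
\begin{align}
\op(a)\op(b)&=\op\big(ab+\tfrac1{2i}\{a,b\}\big)+\Psi^{m+m'-2},\label{comp}\\
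i[\op(a),\op(b)]&=\op(\{a,b\})+\Psi^{m+m'-3}\qquad\text{if $b$ is scalar}.\label{comm}
\end{align}
If $a\in S^0$ is Hermitian and $a\ge2\kappa$ for a fixed $\kappa>0$, then squaring $\op(\sqrt{a-\kappa})$ gives G\aa rding's inequality
\begin{equation}\label{Garding}
\op(a)\ge\kappa+\Psi^{-1}.
\end{equation}
If $b\in S^1$ is real and scalar, then $B=\op(b)$ is essentially self-adjoint on $C^\infty$ and $e^{i\vartheta B}$ preserves every $H^s$. As $[B,\Psi^0]\subset\Psi^0$, the map $\vartheta\mapsto e^{-i\vartheta B}Te^{i\vartheta B}$ is smooth in norm for every $T\in\Psi^0$.

\subsection{Fractional powers of the material derivative}

A function $\phi(\tau,y)$ is \emph{causal} if it vanishes for $\tau\le0$. For smooth causal $\phi$ and $\alpha>0$, set
\[\D^{-\alpha}\phi(\tau)=\frac1{\Gamma(\alpha)}\int_0^\infty r^{\alpha-1}e^{-iUr}\phi(\tau-r)\,dr,\]
and define the positive powers by composing with $\D=\partial_\tau+iU$. These are the Riemann--Liouville operators \cite{SKM} conjugated by $e^{iU\tau}$. They form a group and commute with functions of $y$. Differentiating the kernel gives
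\begin{equation}\label{Dcomm}
[\partial_y,\D^\alpha]=i\alpha U'\D^{\alpha-1},\qquad\alpha\in\R.
\end{equation}
An integration by parts gives Marchaud's formula
\begin{equation}\label{March}
\D^{1/2}\phi(\tau)=\frac1{2\sqrt\pi}\int_0^\infty\frac{\phi(\tau)-e^{-iUr}\phi(\tau-r)}{r^{3/2}}\,dr .
\end{equation}
We take \eqref{March} as the definition of $\D^{1/2}\phi$ for any $\phi\in C^1_b(\R;L^2)$, causal or not. On $e^{-ic\tau}\phi(y)$ it acts as multiplication by the principal value of $(i(U-c))^{1/2}$.

\begin{lemma}\label{lem half}
Let $\phi\in C_b^1(\R;L^2)$ and $\tau\ge1$. Put $A_0=\sup_\R\|\phi\|$, and $A_j=\sup_{[\tau/2,\tau]}\|\D^j\phi\|$ for $j=1,2$. Then
\begin{equation}\label{half1}
\|\D^{1/2}\phi(\tau)\|\le C\big(\sqrt{A_0A_1}+A_0\tau^{-1/2}\big).
\end{equation}
If $\phi\in C_b^2(\R;L^2)$, then also
\begin{equation}\label{half2}
\|\D^{1/2}\D\phi(\tau)\|\le C\big(\sqrt{A_1A_2}+A_1\tau^{-1/2}+A_0\tau^{-3/2}\big).
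\end{equation}
\end{lemma}

\begin{proof}
We use the identity $\partial_r(e^{-iUr}\phi(\tau-r))=-e^{-iUr}\D\phi(\tau-r)$. It shows that the numerator in \eqref{March} has norm at most $\min(2A_0,rA_1)$ for $r\le\tau/2$. For $r>\tau/2$ its norm is at most $2A_0$. This gives \eqref{half1}.

For \eqref{half2}, the range $r\le\tau/2$ is handled in the same way. In the range $r>\tau/2$, the term $\D\phi(\tau)$ contributes $CA_1\tau^{-1/2}$. The other term contributes $CA_0\tau^{-3/2}$ after an integration by parts based on the same identity.
\end{proof}

\section{Reformulation and basic energy structure}\label{sec3}

From now on $\omega,\psi,\rho,v$ denote $k$-th Fourier coefficients in $x$, and $\tau=kt$. Write $\rho=iN^2\xi$. Then \eqref{lin} becomes
\begin{equation}\label{mode}
\D\omega-iU''\psi=N^2\xi,\qquad\D\xi=\psi,\qquad\omega=-\Lambda^2\psi.
\end{equation}
This is a linear ODE for $(\omega,\xi)$ in $H^l\times H^l$, whose generator is bounded uniformly in $k$. Eliminating $\psi$, we obtain
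\[\cP\xi\coloneqq\partial_y(\D^2\partial_y\xi)-k^2\D^2\xi-N^2\xi=0.\]
The inhomogeneous equation $\cP\xi=F$ corresponds to adding $F$ to the right-hand side of the first equation in \eqref{mode}.

By \eqref{MH}, the function $n=(N^2-U'^2/4)^{1/2}$ is smooth and positive. On $L^2(\T;\mathbb C^2)$ we define
\[\A=\begin{pmatrix}\Lambda^{-1}\big(-\partial_yU\partial_y+k^2U+\frac12U''\big)\Lambda^{-1}&\Lambda^{-1}n\\ n\Lambda^{-1}&U\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.\]
To a function $Z=(\Lambda H,G)$ of $(\tau,y)$ we associate
\begin{equation}\label{Vdef}
\V[Z]=\Big(-\D^{1/2}H'-\tfrac i2U'\xi[Z],\ \ ik\,\D^{1/2}H,\ \ iN^2\xi[Z]\Big),\qquad\xi[Z]=\D^{1/2}(iG/n).
\end{equation}

\begin{proposition}\label{prop energy}
The operator $\A$ is self-adjoint, $\|\A\|\le C$, and
\begin{equation}\label{symbol}
\A=\op\big(U+n\jb\eta^{-1}J\big)+\Psi^{-2}.
\end{equation}
Moreover, $\|e^{i\tau\A}\|_{H^l\to H^l}\lesssim\jb\tau^l$ for $l=1,2$. If $\xi$ is smooth and causal and $\cP\xi=F$, then
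\[H=\D^{1/2}\xi,\qquad G=-in\D^{-1}H,\qquad Z=(\Lambda H,G)\]
satisfy
\begin{equation}\label{Zeq}
\partial_\tau Z+i\A Z=S\coloneqq(-\Lambda^{-1}\D^{-1/2}F,\,0),\qquad (v_1,v_2,\rho)=\V[Z].
\end{equation}
In particular, $E=\frac12\|Z\|^2$ is conserved in the absence of a source.
\end{proposition}

\begin{proof}
The first two assertions follow from the quadratic form of $\A$. Formula \eqref{symbol} follows from \eqref{comp}, because the first-order terms cancel in the symmetric product that defines the upper left entry. Since $[\partial_y^l,\A]\in\Psi^{l-1}$, Duhamel's formula and induction on $l$ give the bound on $H^l$.

By \eqref{Dcomm}, $\D^2\partial_y\D^{-1/2}H=\D^{3/2}H'-\frac i2U'\D^{1/2}H$. Differentiating once more, we get Howard's identity
\begin{equation}\label{Howard}
\D^{-1/2}\cP\D^{-1/2}H=\partial_y(\D H')-k^2\D H-\tfrac i2U''H-n^2\D^{-1}H.
\end{equation}
The right-hand side equals
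\[-\Lambda^2\partial_\tau H-i\big(-(UH')'+k^2UH+\tfrac12U''H+nG\big).\]
Together with $\D G=-inH$, this is the equation for $Z$. Finally, $\xi=\D^{1/2}(iG/n)$ and $\psi=\D^{1/2}H$, and \eqref{Dcomm} gives $\psi'=\D^{1/2}H'+\frac i2U'\xi$.
\end{proof}

To apply this to the initial value problem, we cut off the solution in the past in such a way that $S$ decays quickly. Define the moments
\[M_j[\phi](y)=\int_\R\tau^je^{iU(y)\tau}\phi(\tau,y)\,d\tau.\]
An \emph{admissible extension} of a solution $\xi$ of $\cP\xi=0$ is a smooth causal function $\xi^\sharp$ that equals $\xi$ for $\tau\ge1$ and for which $F=\cP\xi^\sharp$ satisfies $M_j[F]=0$ for $0\le j\le3$. Note that $F$ is supported in $0\le\tau\le1$. We set $\N_k=\|\omega(0)\|_{H^8}+\|\rho(0)\|_{H^8}$.

\begin{proposition}\label{prop rep}
Every smooth solution has an admissible extension with $\sup_\tau\|F\|_{H^1}\lesssim\N_k$. For any admissible extension, the function $Z$ associated with $\xi^\sharp$ satisfies, for all $\tau\in\R$,
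\[Z(\tau)=e^{-i\tau\A}f+Z^{\rem}(\tau),\qquad f=\int_0^\infty e^{ir\A}S(r)\,dr,\]
and, with $\tau_+=\max(\tau,0)$,
\begin{equation}\label{rembound}
\|f\|_{H^2}+(1+\tau_+)^{7/2}\big(\|Z^{\rem}(\tau)\|+\|\partial_\tau Z^{\rem}(\tau)\|\big)\lesssim\sup_\tau\|F\|_{H^1}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. Correction of the moments.} Fix a smooth function $\zeta(\tau)$ equal to $0$ for $\tau\le0$ and to $1$ for $\tau\ge1$. We look for $\xi^\sharp=\zeta\xi+\phi$ with $\phi\in C_c^\infty((0,1)\times\T)$. We have
\[M_j[\D\phi]=-jM_{j-1}[\phi],\qquad M_j[\phi']=M_j[\phi]'-iU'M_{j+1}[\phi].\]
Therefore
\[M_j[\cP\phi]=-\big(N^2+j(j+1)U'^2\big)M_j[\phi]+L_{j,1}M_{j-1}[\phi]+L_{j,2}M_{j-2}[\phi],\]
where $L_{j,l}$ is a differential operator of order $l$ with coefficients $O(1)$, and moments of negative index are absent. The conditions $M_j[\cP\phi]=-M_j[\cP(\zeta\xi)]$, $0\le j\le3$, thus form a triangular system that determines $m_j=M_j[\phi]$.

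Take $\phi=e^{-iU\tau}\sum_j\phi_j(\tau)m_j(y)$, where the $\phi_j\in C_c^\infty(0,1)$ are dual to $1,\tau,\tau^2,\tau^3$. Each of the two applications of $\cP$ costs two derivatives, and the triangular system costs three. Hence $\|F\|_{H^1}\lesssim\N_k$.

\textbf{Step 2. Decay of the source.} For $\tau\ge2$,
\[\D^{-1/2}F(\tau)=\pi^{-1/2}e^{-iU\tau}\int_0^1(\tau-r)^{-1/2}e^{iUr}F(r)\,dr.\]
Expand $(\tau-r)^{-1/2}$ to third order in $r$ and use the vanishing moments. This gives
\[\|S(\tau)\|\lesssim\jb\tau^{-9/2}\sup\|F\|_{H^1},\qquad\|S(\tau)\|_{H^2}\lesssim\jb\tau^{-7/2}\sup\|F\|_{H^1}.\]
The integral defining $f$ therefore converges in $H^2$, by Proposition \ref{prop energy}. Since $Z$ is causal, $Z^{\rem}(\tau)=-\int_\tau^\infty e^{-i(\tau-r)\A}S(r)\,dr$, and \eqref{rembound} follows.
\end{proof}

\section{Properties of the energy operator}\label{sec4}

We say that $U$ satisfies (G) if all its critical points are nondegenerate global extrema.

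\subsection{A stationary estimate}

The next lemma is a quantitative form of Miles's observation \cite{Miles} that \eqref{MH} excludes neutral modes with a critical layer. It remains valid at the critical values of $U$.

\begin{lemma}\label{lem stat}
For every $k\ge1$ there is a constant $C_k$ such that
\begin{equation}\label{stat}
\|u\|_{H^{-1}}^2\le C_k\|u\|\,\|(\A-c)u\|\qquad\text{for all }c\in\Sigma,\ u\in L^2(\T;\mathbb C^2).
\end{equation}
If $U$ satisfies {\rm(G)}, then $C_k\lesssim1$.
\end{lemma}

\begin{proof}
Let $r=(\A-c)u$ and $\varepsilon^2=\|u\|\|r\|$, so that $\|r\|\le C\varepsilon$. Write $u=(\Lambda H,G)$ and
\[W=U-c,\qquad a=k^2W+\tfrac12U'',\qquad p=\partial_y\Lambda^{-1}r_1,\qquad q=k^2\Lambda^{-1}r_1,\qquad P=WH'-p.\]
The equation $(\A-c)u=r$ reads
\begin{equation}\label{ode}
P'=aH+nG-q,\qquad WG+nH=r_2.
\end{equation}
Thus $\|P\|_{H^1}+\|H\|_{H^1}\lesssim\|u\|$ and $\|u\|_{H^{-1}}\lesssim\|P\|+\|H\|+\varepsilon$. It suffices to bound $P$ and $H$ by a multiple of $\varepsilon$.

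\textbf{Step 1. The values at a critical layer.} Let $W(y_c)=0$ and $0<\ell\le1$. For $|y-y_c|\le\ell$,
\[|P|+|H|\le C\ell(|H'|+|G|)+C(|p|+|r_2|).\]
We average over this interval and use the embedding $H^1\subset C^{1/2}$. This gives $|P(y_c)|^2+|H(y_c)|^2\lesssim\ell\|u\|^2+\ell^{-1}\|r\|^2$. Optimizing in $\ell$, we obtain
\begin{equation}\label{start}
|P(y_c)|+|H(y_c)|\lesssim\varepsilon.
\end{equation}

\textbf{Step 2. Propagation for fixed $k$.} By \eqref{ode}, $\overline PG=\overline{H'}(r_2-nH)-\overline pG$. Hence $e_0=|P|^2+n^2|H|^2$ satisfies
\begin{equation}\label{e0}
e_0'=2a\re(\overline PH)+(n^2)'|H|^2+O_{L^1}(\varepsilon^2).
\end{equation}
Gronwall's inequality and \eqref{start} prove \eqref{stat}.

Now assume (G). We may take $k$ large. Put $V=n^2-aW$ and $e=|P|^2+V|H|^2$. Then \eqref{e0} gives
\begin{equation}\label{e1}
e'=V'|H|^2+O_{L^1}(\varepsilon^2),\qquad |V'+k^2(W^2)'|\le C.
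\end{equation}
We claim that $\sup|H|\lesssim\varepsilon$. By \eqref{e1} and \eqref{start}, this implies $\sup|P|\lesssim\varepsilon$ and finishes the proof.

Let $(y_-,y_+)$ be a component of $\{W\ne0\}$. By (G), it contains exactly one critical point $y_m$, and $|W|$ increases on $[y_-,y_m]$ and decreases on $[y_m,y_+]$. By nondegeneracy, $|U'|\ge C^{-1}\operatorname{dist}(y,\{U'=0\})$, and $|U(y)-U(\tilde y)|\ge C^{-1}|y-\tilde y|^2$ between consecutive critical points.

\textbf{Step 3. The oscillatory region.} Let $y_*$ be the first zero of $V$ in $[y_-,y_m]$, or $y_*=y_m$ if there is none. On $I=[y_-,y_*]$ we have $V\ge0$. Hence $k|W|\le C$ on $I$, and $|I|\le Ck^{-1/2}$. Integrating \eqref{e1} from $y_-$, we find
\begin{equation}\label{X}
X\coloneqq\sup_Ie+\int_Ik^2|WU'||H|^2\le C\int_I|H|^2+O(\varepsilon^2).
\end{equation}
Let $n_0=\min n$ and $\ell=k^{-3/4}$. We estimate the last integral on three sets.

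Where $k|W|\le n_0/2$ we have $V\ge n_0^2/2$, so $|H|^2\le CX$. This set contributes at most $Ck^{-1/2}X$.

Where $k|W|\ge n_0/4$, the distance to the critical point preceding $y_m$ is at least $C^{-1}k^{-1/2}$. If in addition $y\le y_m-\ell$, then $k^2|WU'|\ge C^{-1}k^{1/4}$. This set contributes at most $Ck^{-1/4}X$.

Suppose finally that $I$ contains a point with $y\ge y_m-\ell$ and $k|W|\ge n_0/2$. Since $k\ell^2$ is small, $k|W|\ge n_0/4$ on $I'=[y_m-2\ell,y_*]$, and $I'\subset I$. On $I'$ we have $|H'|\le Ck(X^{1/2}+|p|)$. Therefore
\[\int_{I'}|H|^2\le C\int_{y_m-2\ell}^{y_m-\ell}|H|^2+C\ell^2\int_{I'}|H'|^2\le C(k^{-1/4}+\ell^3k^2)X+O(\varepsilon^2).\]

As $\ell^3k^2=k^{-1/4}$, inequality \eqref{X} yields $X\lesssim\varepsilon^2$ for large $k$. This bounds $P$ on $I$, and it bounds $H$ where $k|W|\le n_0/2$. Integrating $H'=(P+p)/W$ over the rest of $I$, we conclude that $\sup_I(|P|+|H|)\lesssim\varepsilon$. The same holds on the corresponding interval $[y_{**},y_+]$ to the right of $y_m$.

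\textbf{Step 4. The evanescent region.} Assume that $I''=[y_*,y_{**}]$ is not a point. If $y_*<y_m$, then $V(y_*)=0$ and $k|W(y_*)|\ge n_0/2$. For $y=y_*+d\in[y_*,y_m]$, we then have
\[V(y)\le Cd-k^2\big(W(y)^2-W(y_*)^2\big)\le Cd-C^{-1}kd^2.\]
The same argument applies on $[y_m,y_{**}]$. Thus, on $I''$, we have $k|W|\ge n_0/2$ and $V/|W|\le C$, and $V\le0$ except within distance $C/k$ of the endpoints. By \eqref{ode},
\[\big(\re P\overline H\big)'=W|H'|^2-\frac VW|H|^2+O_{L^1}(\varepsilon^2)\qquad\text{on }I''.\]
The boundary values are controlled by Step 3, so
\[\int_{I''}|W||H'|^2\le O(\varepsilon^2)+C\int_{I''\cap\{V>0\}}|H|^2\le O(\varepsilon^2)+Ck^{-2}\int_{I''}|H'|^2.\]
For large $k$ the last term is absorbed on the left. Hence $\int_{I''}|H'|^2\lesssim\varepsilon^2$, and the claim follows.
\end{proof}

\begin{corollary}\label{cor ac}
If $I$ is an interval that meets $\Sigma$, then
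\begin{equation}\label{cluster}
\|\jb{\partial_y}^{-1}\one_I(\A)\|^2=\|\one_I(\A)\jb{\partial_y}^{-1}\|^2\le C_k|I|.
\end{equation}
The operator $\A$ is purely absolutely continuous on the range of $\Pi\coloneqq\one_\Sigma(\A)$. The range of $1-\Pi$ has an orthonormal basis of smooth eigenfunctions.
\end{corollary}

\begin{proof}
Apply \eqref{stat} to $u=\one_I(\A)u$ with $c\in I\cap\Sigma$. This gives \eqref{cluster}, which shows that the spectral measure of any vector in $H^1$ has a bounded density on $\Sigma$. Since $\A-U\in\Psi^{-1}$ is compact, the spectrum outside $\Sigma$ is discrete. The eigenfunctions are smooth because $(U-c)u=-(\A-U)u$ and $U-c$ does not vanish.
\end{proof}

\subsection{Commutator estimates}

In this subsection we assume (G). We construct pairs $(K,B)$ and intervals $I\subset[-3,3]$ such that
\begin{equation}\label{Mourre}
\begin{gathered}
\|(\ad_B^jK)(K+i)^{-1}\|\lesssim1\quad(1\le j\le7),\\
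\one_I(K)\,i[K,B]\,\one_I(K)\ge\kappa\one_I(K),\qquad\kappa\gtrsim1,\qquad|I|\gtrsim1.
\end{gathered}
\end{equation}
We begin near $U_{\min}$. Let $w=U-U_{\min}$ and $g=U'^2/w$. By nondegeneracy $g$ is smooth, and $g=2U''>0$ at the zeros of $w$. For $0<\delta\le1$, define
\[\sigma=\frac{\delta\jb\eta}{1+\delta\jb\eta},\qquad b=-U'\eta\sigma,\qquad B=\op(b),\qquad K=\frac{\A-U_{\min}}\delta.\]
Uniformly in $\delta$, we have $\sigma\in S^0$ and $\sigma/\delta\in S^1$. Hence $B\in\Psi^1$ and $B/\delta\in\Psi^2$.

\begin{lemma}\label{lem threshold}
There are $\theta>0$ and $\delta_*\gtrsim1$ such that \eqref{Mourre} holds with $I=[\lambda-2\theta,\lambda+2\theta]$ for all $0<\delta\le\delta_*$ and $\frac12\le\lambda\le2$. Moreover,
\begin{equation}\label{weights}
\|\jb{\partial_y}^{-j}(K+i)^{-1}\jb B^j\|\lesssim\delta^{1/2},\qquad j=1,2.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. The first commutator.} By \eqref{symbol} and \eqref{comm},
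\[i[K,B]=\op\big(\{w+n\jb\eta^{-1}J,\ b/\delta\}\big)+\Psi^{-1}.\]
A direct computation gives
\[\frac{\sigma}{\delta\jb\eta}=1-\sigma,\qquad\partial_\eta(\eta\sigma)=\sigma(2-\sigma)-\sigma(1-\sigma)\jb\eta^{-2}.\]
It follows that
\begin{equation}\label{first}
i[K,B]=\op\Big(\delta^{-1}\sigma(2-\sigma)gw+(1-\sigma)\big(nU''+(2-\sigma)n'U'\big)J\Big)+\Psi^{-1}.
\end{equation}

\textbf{Step 2. Higher commutators.} Suppose that $e\in S^0$ and $e/\delta\in S^1$. Since $w=\delta K+\Psi^{-1}$, formula \eqref{comp} gives
\begin{equation}\label{divide}
\delta^{-1}\op(ew)=\op(e)K+\Psi^0.
\end{equation}
Hence $[B,K]\in\Psi^0K+\Psi^0$ by \eqref{first}. This class is stable under $\ad_B$, because $[B,\Psi^0]\subset\Psi^0$. The first line of \eqref{Mourre} follows.

\textbf{Step 3. Positivity.} The two branches need different treatments, which we encode in the matrix $L=\frac12-\frac14J$. Its eigenvalues are $\frac14$ and $\frac34$, and $LJ=\frac12J-\frac14$. Set
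\[s=U'(\sigma/\delta)^{1/2}(2-\sigma-L)^{1/2}\in S^{1/2},\qquad T=\op(\sigma gL).\]
All these symbols are Hermitian functions of $J$, so they commute. By \eqref{comp},
\begin{align*}
\op(s)^2&=\op\big(\delta^{-1}\sigma(2-\sigma-L)gw\big)+\Psi^{-1},\\
\re(TK)&=\op\big(\delta^{-1}\sigma Lgw+(1-\sigma)gn(\tfrac12J-\tfrac14)\big)+\Psi^{-1}.
\end{align*}
Subtracting these from \eqref{first}, we obtain
\begin{equation}\label{split}
i[K,B]=\op(s)^2+\re\big(T(K-\lambda)\big)+\op(m)+\Psi^{-1},
\end{equation}
where
\[m=\lambda\sigma gL+(1-\sigma)\Big[\tfrac14gn+\big(n(U''-\tfrac12g)+(2-\sigma)n'U'\big)J\Big].\]
At the zeros of $w$, the coefficient of $J$ in the square bracket vanishes. At these points $m\ge g\big(\frac18\sigma+\frac14(1-\sigma)n\big)$, which is bounded below by a positive constant. The symbol $m$ is Lipschitz in $y$, uniformly in $\eta,\delta,\lambda$, and does not depend on $k$. So there are fixed $\kappa,C>0$ with $m+Cw\ge4\kappa$ everywhere. By \eqref{Garding},
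\[\op(m)\ge2\kappa-Cw+\Psi^{-1}=2\kappa-C\delta K+\Psi^{-1}.\]
If $u=\one_I(K)u$, then $\|(K-\lambda)u\|\le2\theta\|u\|$, and $\|u\|_{H^{-1}}\lesssim\delta^{1/2}\|u\|$ by Lemma \ref{lem stat}. Therefore \eqref{split} gives
\[\jb{i[K,B]u,u}\ge\big(2\kappa-C\theta-C\delta-O(\delta^{1/2})\big)\|u\|^2.\]
We choose $\theta$ small and then $\delta_*\gtrsim1$ small. This proves \eqref{Mourre}.

\textbf{Step 4. Comparison of the weights.} Let $\mathcal R=(K+i)^{-1}$. Lemma \ref{lem stat} with $c=U_{\min}$ gives $\|\jb{\partial_y}^{-1}\mathcal R\|\lesssim\delta^{1/2}$. Both $B\jb{\partial_y}^{-2}B$ and $\jb{\partial_y}^{-2}B^2$ are of the form
\[\op(ew)+\delta\Psi^0,\qquad e=g\sigma^2\eta^2\jb\eta^{-2}.\]
By \eqref{divide} they belong to $\delta(\Psi^0K+\Psi^0)$. Hence
\[\|\jb{\partial_y}^{-1}B\mathcal R\|^2\lesssim\delta,\qquad\|\jb{\partial_y}^{-2}B^2\mathcal R\|\lesssim\delta.\]
By Step 2, $\ad_B^l\mathcal R=\mathcal RT_l$ with $\|T_l\|\lesssim1$ for $l\le2$. Since $\mathcal RB^j=\sum_l\binom jlB^{j-l}(-\ad_B)^l\mathcal R$, we obtain \eqref{weights}.
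\end{proof}

The endpoint $U_{\max}$ reduces to this case. Indeed, conjugating $-\A$ by $\operatorname{diag}(1,-1)$ gives the operator associated with $-U$. We use the same $\delta_*$ at both ends, and assume that $4\delta_*<U_{\max}-U_{\min}$. The rest of $\Sigma$ is simpler.

\begin{lemma}\label{lem interior}
Let $c\in[U_{\min}+\delta_*,U_{\max}-\delta_*]$, $K=\A-c$ and $B=\op(-U'\eta)$. There is $\theta\gtrsim1$, independent of $c$, such that \eqref{Mourre} holds with $I=[-2\theta,2\theta]$. Moreover, $\|\jb{\partial_y}^{-j}\jb B^j\|\lesssim1$ for $j=1,2$.
\end{lemma}

\begin{proof}
Only the positivity needs a proof. We have $i[K,B]=U'^2+\Psi^{-1}$, and (G) gives
\[U'^2\ge C^{-1}(U-U_{\min})(U_{\max}-U)\ge C^{-1}\delta_*-C|U-c|.\]
If $u=\one_I(K)u$, then $\|u\|_{H^{-1}}\lesssim\theta^{1/2}\|u\|$ by \eqref{cluster}. Since $U-c=K+\Psi^{-1}$, also $\|(U-c)u\|\lesssim\theta^{1/2}\|u\|$. Thus $\jb{i[K,B]u,u}\ge(C^{-1}\delta_*-O(\theta^{1/2}))\|u\|^2$, and it remains to choose $\theta\gtrsim1$ small.
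\end{proof}

\section{Terminal-time-dependent weighted energy estimates}\label{sec5}

We use the weight
\[h(x)=\int_x^\infty\jb r^{-6}\,dr.\]
It is decreasing, of order $0$ at $-\infty$ and of order $-5$ at $+\infty$. By Peetre's inequality,
\begin{equation}\label{hbounds}
h(x)\ge C^{-1}\jb x^{-5},\qquad h(x+a)\le C\jb a^{-5}\jb x^5\qquad(x\in\R,\ a\ge0).
\end{equation}

\begin{proposition}\label{prop terminal}
Let $K$ be bounded and self-adjoint. Let $B$ be self-adjoint, with $\vartheta\mapsto e^{-i\vartheta B}Ke^{i\vartheta B}$ smooth in norm. Assume \eqref{Mourre} with $I=[\lambda-2\theta,\lambda+2\theta]\subset[-3,3]$. Let $\chi$ be smooth and supported in $[\lambda-\theta,\lambda+\theta]$, with each derivative $O(1)$. Then
\begin{equation}\label{abstract}
\|\jb B^{-j}e^{-i\tau K}\chi(K)\jb B^{-j}\|\lesssim\jb\tau^{-j},\qquad0\le j\le\tfrac52,\quad\tau\in\R.
\end{equation}
\end{proposition}

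\begin{proof}
\textbf{Step 1. Reduction to bounded commutators.} For $z$ in a compact set, the resolvent identity and \eqref{Mourre} give $\|\ad_B^j(K-z)^{-1}\|\lesssim|\im z|^{-j-1}$ for $j\le7$. By the Helffer--Sj\"ostrand formula \cite{Zworski},
\begin{equation}\label{HS}
\|\ad_B^j\phi(K)\|\lesssim1\qquad(0\le j\le7)
\end{equation}
for every $\phi\in C_c^\infty(-5,5)$ with derivatives $O(1)$.

Fix such a $\phi$ with $\phi(x)=x$ on $[-4,4]$. Put $K_0=\phi(K)$ and $\Gamma=i[K_0,B]$. The function $x-\phi(x)$ is a product of two smooth functions that vanish on $I$. The Leibniz rule therefore gives $\one_I(K)[K-K_0,B]\one_I(K)=0$, and
\begin{equation}\label{Gamma}
\one_I(K)\Gamma\one_I(K)\ge\kappa\one_I(K).
\end{equation}
Let $u(\tau)=e^{-i\tau K}\chi(K)u_0=e^{-i\tau K_0}\chi(K)u_0$. For a terminal time $s\ge0$ and a parameter $R\ge1$, define
\[X=\frac1R\Big(B+\frac\kappa2(s-\tau)\Big),\qquad E_s(\tau)=\jb{h(X)u,u},\qquad z=(X+i)^{-3}u.\]
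Since $h'=-\jb x^{-6}$,
\begin{equation}\label{dE}
\frac d{d\tau}E_s=\jb{i[K_0,h(X)]u,u}+\frac\kappa{2R}\|z\|^2.
\end{equation}

\textbf{Step 2. The dissipation generated by the weight.} We show that
\begin{equation}\label{dissip}
i[K_0,h(X)]=-(X-i)^{-3}\big(R^{-1}\Gamma+O(R^{-2})\big)(X+i)^{-3}.
\end{equation}
Write $\jb x^{-6}=\int\gamma(\vartheta)e^{i\vartheta x}d\vartheta$. The function $\gamma$ is the decaying fundamental solution of $(1-\partial_\vartheta^2)^3$, and its derivatives up to order five are integrable. We have $h(x)=h(0)-\int\gamma(\vartheta)(i\vartheta)^{-1}(e^{i\vartheta x}-1)\,d\vartheta$. Duhamel's formula then gives
\[i[K_0,h(X)]=-\frac1R\int\gamma(\vartheta)e^{i\vartheta X}\widetilde\Gamma(\vartheta)\,d\vartheta,\qquad\widetilde\Gamma(\vartheta)=\int_0^1e^{-ir\vartheta X}\Gamma e^{ir\vartheta X}dr.\]
Here $\widetilde\Gamma(0)=\Gamma$, and by \eqref{HS} the derivatives of $\widetilde\Gamma$ of orders one to six are $O(R^{-1})$. Using $\jb X^6e^{i\vartheta X}=(1-\partial_\vartheta^2)^3e^{i\vartheta X}$ and integrating by parts, we obtain
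\[\jb X^6\,i[K_0,h(X)]=-R^{-1}\Gamma+O(R^{-2}).\]
On the other hand, commuting three factors of $X$ gives $(X+i)^3\Gamma(X+i)^{-3}=\Gamma+O(R^{-1})$. Thus the self-adjoint operator
\[Y=i[K_0,h(X)]+R^{-1}(X-i)^{-3}\Gamma(X+i)^{-3}\]
satisfies $\|\jb X^6Y\|=\|Y\jb X^6\|\lesssim R^{-2}$. By interpolation $\|\jb X^3Y\jb X^3\|\lesssim R^{-2}$, which is \eqref{dissip}.

\textbf{Step 3. Monotonicity.} Choose $\chi_1\in C_c^\infty(I)$ equal to $1$ on $[\lambda-\theta,\lambda+\theta]$, with derivatives $O(1)$. Since $u=\chi_1(K)u$, estimate \eqref{HS} gives
\[z=(X+i)^{-3}\chi_1(K)(X+i)^3z=\chi_1(K)z+O(R^{-1}\|z\|).\]
Hence $\jb{\Gamma z,z}\ge(\kappa-O(R^{-1}))\|z\|^2$ by \eqref{Gamma}. Inserting this and \eqref{dissip} into \eqref{dE}, we find
\[\frac d{d\tau}E_s\le-\frac1R\Big(\frac\kappa2-O(R^{-1})\Big)\|z\|^2\le0\]
for a suitable $R\lesssim1$.

\textbf{Step 4. Comparison of the endpoints.} At $\tau=s$ the translation vanishes, and at $\tau=0$ it equals $\kappa s/(2R)$. By \eqref{hbounds},
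\[\|\jb B^{-5/2}u(s)\|^2\lesssim E_s(s)\le E_s(0)\lesssim\jb s^{-5}\|\jb B^{5/2}\chi(K)u_0\|^2\lesssim\jb s^{-5}\|\jb B^{5/2}u_0\|^2.\]
The last step uses \eqref{HS} and interpolation. This proves \eqref{abstract} for $j=\frac52$ and $\tau\ge0$. Interpolation with $j=0$ gives the other values of $j$, and taking adjoints gives $\tau\le0$.
\end{proof}

We now apply this to $\A$. Take $\chi_0\in C_c^\infty(\frac12,2)$ with $\sum_{l\in\mathbb Z}\chi_0(2^lx)=1$ for $x>0$. For $\delta=2^{-l}\delta_*$ with $l\ge0$, put
\[\chi_\delta(x)=\chi_0\Big(\frac{x-U_{\min}}\delta\Big)+\chi_0\Big(\frac{U_{\max}-x}\delta\Big).\]
We add one more index, $\delta=1$ (we may assume $\delta_*<1$), and define its cutoff so that $\sum_\delta\chi_\delta$ is the indicator function of the interior of $\Sigma$. By Corollary \ref{cor ac}, $\Pi=\sum_\delta\chi_\delta(\A)$ strongly.

\begin{corollary}\label{cor dyadic}
Assume {\rm(G)}. For every index $\delta$, all $\tau\in\R$ and $j=1,2$,
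\[\|\chi_\delta(\A)f\|\lesssim\delta^{1/2}\|f\|_{H^1},\qquad\|e^{-i\tau\A}\chi_\delta(\A)f\|_{H^{-j}}\lesssim\delta\jb{\delta\tau}^{-j}\|f\|_{H^j}.\]
\end{corollary}

\begin{proof}
The first bound follows from \eqref{cluster}. For the second, let $\delta\le\delta_*$ and consider the part near $U_{\min}$. With $K$ and $B$ as in Lemma \ref{lem threshold} and $\tilde\chi(x)=(1+x^2)\chi_0(x)$,
\[e^{-i\tau\A}\chi_0(K)=e^{-i\tau U_{\min}}(K+i)^{-1}\,e^{-i\delta\tau K}\tilde\chi(K)\,(K-i)^{-1}.\]
Split $\tilde\chi$ into boundedly many pieces supported in intervals of length $2\theta$, and apply Proposition \ref{prop terminal} at time $\delta\tau$. By \eqref{weights} and its adjoint, each of the two resolvents contributes a factor $\delta^{1/2}$. The part near $U_{\max}$ is the same. For $\delta=1$ we split the cutoff into $O(1)$ pieces and use Lemma \ref{lem interior}.
\end{proof}

\section{Proof of the main theorems}\label{sec6}

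\subsection{Decomposition and convergence}\label{sub dec}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take the admissible extension given by Proposition \ref{prop rep}, and write
\[Z=Z^{\osc}+Z^c+Z^{\rem},\qquad Z^{\osc}=e^{-i\tau\A}(1-\Pi)f,\qquad Z^c=e^{-i\tau\A}\Pi f.\]
For $\tau\ge1$ the solution is $\V[Z]$. We define its oscillating part, for all $\tau$, as $\V[Z^{\osc}]$.

\textbf{Step 1. The neutral waves.} By \eqref{March} and translation invariance in time, there is an operator $\mathcal W$ on $L^2$ such that
\begin{equation}\label{W}
\V[e^{-i(\cdot)\A}u](\tau)=\mathcal We^{-i\tau\A}u,\qquad\|\mathcal W\|\lesssim1.
\end{equation}
Let $u=(\Lambda H,G)$ be an eigenfunction with eigenvalue $c\notin\Sigma$. The derivation of \eqref{Howard} remains valid with $\D$ replaced by the nonvanishing function $i(U-c)$. Hence $e^{-ic\tau}\mathcal Wu$ is a nonzero neutral wave, with $\xi=e^{-ic\tau}(i(U-c))^{-1/2}H$. By Corollary \ref{cor ac} and \eqref{W}, $\V[Z^{\osc}]$ is a series of neutral waves, which converges in $L^2$ uniformly in $\tau$.

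\textbf{Step 2. The remainder.} The components of $Z^{\rem}$ satisfy $H=\D(iG/n)$, because the second component of $S$ vanishes. We apply \eqref{half1} to $G$ and $H'$, and \eqref{half2} to $iG/n$. By \eqref{rembound}, for $\tau\ge1$,
\begin{equation}\label{rem}
\|\V[Z^{\rem}](\tau)\|\lesssim\N_k\tau^{-1/2},\qquad\|\V_2[Z^{\rem}](\tau)\|\lesssim\N_k\tau^{-3/2},
\end{equation}
where $\V_2$ is the second component of $\V$.

\textbf{Step 3. The continuous part.} Let $Z=(\Lambda H,G)$ be any solution of $\partial_\tau Z+i\A Z=0$. If $T\in\Psi^m$, then $\D(TZ)=i(UT-T\A)Z$, and $UT-T\A\in\Psi^{m-1}$. Consequently,
\begin{equation}\label{gain}
\|\D G\|+\|\D H'\|+\|H\|\lesssim\|Z\|_{H^{-1}},\qquad\|\D H\|\lesssim\|Z\|_{H^{-2}}.
\end{equation}
By absolute continuity, $Z^c(\tau)$ tends weakly to zero in $L^2$, and hence strongly in $H^{-1}$. So \eqref{half1} and \eqref{gain} show that $\V[Z^c](\tau)\to0$ in $L^2$.

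\textbf{Step 4. Summation.} By \eqref{rembound}, \eqref{W} and \eqref{rem}, both parts of the solution are bounded by $Ck^C\N_k$ for $\tau\ge1$. For $0\le\tau\le1$ this follows from \eqref{mode} and \eqref{W}. The constant $C_k$ of Lemma \ref{lem stat} does not enter these bounds. For large $s_0$ they are square summable in $k$, with sum at most $C\N_{in}^2$. Dominated convergence gives the limit on $\T^2$. The decomposition is unique because an almost periodic function of $t$ that tends to zero vanishes identically.
\end{proof}

\subsection{The decay rates}

\begin{proof}[Proof of Theorem \ref{thm2}(a)]
Let $Z^\delta=e^{-i\tau\A}\chi_\delta(\A)f$, so that $\V[Z^c]=\sum_\delta\V[Z^\delta]$ by \eqref{W}. Let $\tau\ge1$. By Corollary \ref{cor dyadic} and \eqref{gain}, we may apply \eqref{half1} to the components $G$ and $H'$ of $Z^\delta$, and \eqref{half2} to $iG/n$, with
\[A_0\lesssim\delta^{1/2}\N_k,\qquad A_1\lesssim\delta\jb{\delta\tau}^{-1}\N_k,\qquad A_2\lesssim\delta\jb{\delta\tau}^{-2}\N_k.\]
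Since $\delta\jb{\delta\tau}^{-1}\le\tau^{-1}$, the first inequality gives
\[\|\V_1[Z^\delta](\tau)\|+\|\V_3[Z^\delta](\tau)\|\lesssim\delta^{1/4}\tau^{-1/2}\N_k.\]
Since $\delta\jb{\delta\tau}^{-1}\le\delta^{1/2}\tau^{-1/2}$, the second gives
\[\|\V_2[Z^\delta](\tau)\|\lesssim\big(\delta\jb{\delta\tau}^{-3/2}+\delta^{1/2}\tau^{-1}\big)\N_k.\]
The sums over dyadic $\delta\le1$ are $O(\tau^{-1/2}\N_k)$ and $O(\tau^{-1}\N_k)$, respectively. We add \eqref{rem}, use $\tau\ge t$, and sum over $k$. This proves \eqref{rate1} and \eqref{rate2}.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem \ref{thm2}(b)]
In this proof $k$ is fixed, and all constants may depend on it. Let $c_0=U_{\min}$. Let $(y_0,y_1)$ be a component of $\{U>c_0\}$, and let $d(y)$ be the distance to its endpoints. Then $U-c_0$ is comparable to $d^2$ on this interval.

\textbf{Step 1. Quasimodes at the threshold.} Fix $L\ge1$, and let $\delta>0$ be small depending on $L$. Put $c=c_0\pm\delta$ and $r=(\delta/L)^{1/3}$. Since $\delta/r^2\to0$, the function $W=U-c$ is comparable to $d^2$ on $\{d\ge r\}$.

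On this set, let $H_c$ be the real solution of the homogeneous version of \eqref{ode},
\[P=WH_c',\qquad WP'=-VH_c,\qquad G=-nH_c/W,\qquad V=n^2-aW,\]
with $(H_c,P)=(1,0)$ at the midpoint. By \eqref{e0}, $P^2+n^2H_c^2$ is bounded above and below, uniformly in $\delta$ and $L$.

Let $\vartheta$ vanish outside $\{d\ge r\}$ and equal $1$ on $\{d\ge2r\}$, with $|\vartheta^{(j)}|\le Cr^{-j}$. Set $u_\delta=(\Lambda(\vartheta H_c),\vartheta G)$. Since $H_c'^2+G^2$ is comparable to $d^{-4}$,
\begin{equation}\label{qm1}
C^{-1}r^{-3/2}\le\|u_\delta\|\le Cr^{-3/2}.
\end{equation}
The second component of $(\A-c)u_\delta$ vanishes, and the first is $-\Lambda^{-1}[(W\vartheta'H_c)'+\vartheta'P]$. On the support of $\vartheta'$ we have $V\ge C^{-1}$. With $\varpi=W(W\vartheta')'/V$, the ODE gives
\[\vartheta'P=(W\vartheta'H_c+\varpi P)'-\varpi'P.\]
The functions $W\vartheta'$, $\varpi$ and $\varpi'$ are bounded by $Cr$ and supported in a set of length at most $2r$. Hence
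\begin{equation}\label{qm2}
\|(\A-c)u_\delta\|\le Cr^{3/2}.
\end{equation}

Take $c=c_0-\delta$. Then \eqref{qm1} and \eqref{qm2} show that $\A$ has spectrum within distance $C\delta/L$ of $c$. If $L$ is large, this gives an eigenvalue in $[c_0-\frac32\delta,c_0-\frac12\delta]$ for every small $\delta$. The same holds above $U_{\max}$, which proves the assertion on the neutral waves.

\textbf{Step 2. Choice of the data.} From now on $c=c_0+\delta$. By \eqref{stat}, \eqref{qm1} and \eqref{qm2}, $u_\delta$ is bounded in $H^{-1}$. Every weak limit point $u^0$ as $\delta\to0$ satisfies $\A u^0=c_0u^0$. Its first component is $\Lambda H^0$, where $H^0=H_{c_0}\one_{(y_0,y_1)}$.

Take nonzero, nonnegative functions $\zeta_1\in C_c^\infty(0,1)$ and $\zeta_2\in C_c^\infty(y_0,y_1)$, and put
\[F=\D^4\big(e^{-ic_0\tau}\zeta_1(\tau)\zeta_2(y)H^0(y)\big).\]
The moments $M_0[F],\dots,M_3[F]$ vanish. So the causal solution $\xi^\sharp$ of $\cP\xi^\sharp=F$ is an admissible extension of a smooth solution of \eqref{mode}. This solution is our example. The argument of Subsection \ref{sub dec} applies to this extension, and by uniqueness it yields the decomposition of Theorem \ref{thm1}.

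The Laplace transform in $\tau$ turns $\D^\alpha$ into $(i(U-c))^\alpha$ for $\im c>0$. Letting $c\to c_0$ in this rule, we obtain
\[\jb{f,u^0}=\int_0^\infty e^{ic_0\tau}\jb{S(\tau),u^0}\,d\tau=-\int\zeta_1\,d\tau\int\big(i(U-c_0)\big)^{7/2}\zeta_2(H^0)^2\,dy\ne0.\]
Thus $\jb{f,u_\delta}$ tends to a nonzero limit that does not depend on $L$.

Let $\Pi_\delta$ be the spectral projection of $\A$ on $[c_0+\frac12\delta,c_0+\frac32\delta]$. The dual form of \eqref{stat} gives $\|(\A-c_0+i\delta)^{-1}f\|\le C\delta^{-1/2}\|f\|_{H^1}$. By \eqref{qm2},
\[|\jb{(1-\Pi_\delta)f,u_\delta}|\le C\|(\A-c_0+i\delta)^{-1}f\|\,\|(\A-c)u_\delta\|\le CL^{-1/2}\|f\|_{H^1}.\]
We now fix $L$ large. Then $|\jb{\Pi_\delta f,u_\delta}|$ is bounded below, and \eqref{qm1} gives
\begin{equation}\label{mass}
\liminf_{\delta\to0}\delta^{-1}\|\Pi_\delta f\|^2>0.
\end{equation}
In particular, $\Pi f\ne0$.

\textbf{Step 3. The rate $t^{-1/2}$.} Suppose that $\V[Z-Z^{\osc}]=o(\tau^{-1/2})$ in $L^2$. With $\zeta$ as in the proof of Proposition \ref{prop rep}, let $Z^\flat=Z-\zeta Z^{\osc}$. This function is causal, and $\|Z^\flat(\tau)\|\to\|\Pi f\|$.

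By \eqref{March}, $\V[(1-\zeta)Z^{\osc}]=O(\tau^{-1/2}\|(1-\Pi)f\|)$ for $\tau\ge2$. For a single eigenfunction the bound improves to $C\tau^{-3/2}$, by an integration by parts in $r$, since $U-c$ does not vanish. By approximation, $\V[(1-\zeta)Z^{\osc}]=o(\tau^{-1/2})$. Hence $\V[Z^\flat]=o(\tau^{-1/2})$.

By \eqref{Vdef}, $\V[Z^\flat]$ controls $\D^{1/2}$ of the components $G$, $H'$ and $kH$ of $Z^\flat$. Applying $\D^{-1/2}$, we find
\[\|Z^\flat(\tau)\|\le C\int_0^\tau(\tau-r)^{-1/2}\|\V[Z^\flat](r)\|\,dr\longrightarrow0.\]
This contradicts $\Pi f\ne0$. As $v_2^{\dec}=O(t^{-1})$, the first lower bound follows.

\textbf{Step 4. The rate $t^{-1}$.} By \eqref{cluster}, $\|\Lambda^{-1}\one_I(\A)f\|\le C|I|\,\|f\|_{H^1}$ for all intervals $I\subset\Sigma$. So there is a bounded function $\mathsf H:\Sigma\to L^2$ with $\Lambda^{-1}(\one_I(\A)f)_1=\int_I\mathsf H(c)\,dc$, and
\[\V_2[Z^c](\tau)=ik\int_\Sigma e^{-ic\tau}\big(i(U-c)\big)^{1/2}\mathsf H(c)\,dc.\]
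The vectors $\delta^{-1}\Pi_\delta f$ are bounded in $H^{-1}$. Along a sequence $\delta\to0$ they converge weakly to some $u^*=(\Lambda H^*,G^*)$ with $\A u^*=c_0u^*$. By \eqref{mass}, $\jb{u^*,f}>0$. If $H^*$ vanished, the first row of $\A u^*=c_0u^*$ would give $G^*=0$. Hence $H^*\ne0$.

Put $\varphi=(i(U-c_0))^{1/2}H^*$, which is nonzero. Define
\[\mu(c)=\big\langle(i(U-c))^{1/2}\mathsf H(c),\varphi\big\rangle\one_\Sigma(c),\qquad\mu_\delta(x)=\mu(c_0+\delta x).\]
Along a subsequence, $\mu_\delta$ converges weak-$*$ in $L^\infty$ to a function $\mu_*$ supported in $[0,\infty)$. By construction, $\int_{1/2}^{3/2}\mu_*\,dx=\|\varphi\|^2>0$.

Suppose that $v_2^{\dec}=o(t^{-1})$. Then $\V_2[Z^c]=o(\tau^{-1})$ by \eqref{rem}, and
\[\Big|\int e^{-ixs}\mu_\delta(x)\,dx\Big|=\frac1{k\delta}\big|\jb{\V_2[Z^c](s/\delta),\varphi}\big|\longrightarrow0\]
locally uniformly in $s>0$. So the Fourier transform of $\mu_*$ vanishes on $(0,\infty)$. It is also the boundary value of a function holomorphic in the lower half-plane. By the reflection principle it vanishes identically, which is a contradiction. Adding the conjugate mode $-k$ gives real data and completes the proof.
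\end{proof}

\subsection{Trapping at a local extremum}

\begin{proof}[Proof of Theorem \ref{thm2}(c)]
After a reflection in $x$, we may assume that $y_0$ is a nondegenerate local minimum with $c_0=U(y_0)>U_{\min}$. Then $c_0$ lies in the interior of $\Sigma$. Choose a closed interval $I$ centered at $y_0$ such that $U>c_0$ on $I\setminus\{y_0\}$.

\textbf{Step 1. A trapped wave.} For $c<c_0$, consider the form
\[\int_I\Big((U-c)^2\big(|\xi'|^2+k^2|\xi|^2\big)-N^2|\xi|^2\Big)dy,\qquad\xi\in H_0^1(I).\]
Its lowest eigenvalue is continuous in $c$, and is positive for $c=c_0-2\max N/k$. For $c=c_0-\min N/(2k)$ and large $k$ it is negative, as one sees by testing with a bump of width $k^{-3/4}$ at $y_0$. So it vanishes at some $c_k$ between these two values.

Let $\xi_k$ be the corresponding real eigenfunction, with $\|\xi_k\|_{L^2(I)}=1$. Then $\cP(e^{-ic_k\tau}\xi_k)=0$ on $I$. Since $U-c_k\ge C^{-1}k^{-1}$, each derivative of $\xi_k$ is $O(1)$.

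Let $\vartheta$ be a fixed smooth function that vanishes near $y_0$. Testing the equation with $\vartheta^2\xi_k$ gives $\|\vartheta\xi_k\|\le Ck^{-1}\|\vartheta'\xi_k\|$ for large $k$. Iterating this and using the equation, we see that $\xi_k$ and its derivatives decay faster than any power of $k$ away from $y_0$. Multiplying by a cutoff, we obtain $\tilde\xi_k\in C_c^\infty(I)$ such that
\[\|\cP(e^{-ic_k\tau}\tilde\xi_k)\|_{H^l}\le C_{l,M}k^{-M}\quad\text{for all }l,M,\qquad\|\tilde\psi_k\|\ge C^{-1}k^{-1},\]
where $\tilde\psi_k=i(U-c_k)\tilde\xi_k$.

\textbf{Step 2. Failure of algebraic decay.} Let $\psi$ be the stream function of the exact solution of \eqref{mode} with data $(\xi,\psi)=(\tilde\xi_k,\tilde\psi_k)$. The uniform bound of Theorem \ref{thm1} and Duhamel's formula give
\[\|\psi(\tau)-e^{-ic_k\tau}\tilde\psi_k\|\le C_M\,\tau k^{-M}\qquad\text{for all }M.\]
Fix $m$ and put $T=k^m$. For large $k$,
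\[\Big\|\frac1T\int_T^{2T}e^{ic_k\tau}\psi(\tau)\,d\tau\Big\|\ge C^{-1}k^{-1}.\]
The distance from $c_k$ to $\R\setminus\Sigma$ is bounded below. By \eqref{W} and the spectral theorem, the oscillating part contributes at most $Ck^CT^{-1}$ to this average. If the estimate in (c) held, the decaying part would contribute at most $Ck^CT^{-\alpha}$. These constants may depend on $s$ and $\alpha$, but not on $m$. We reach a contradiction by taking $m$ large and letting $k\to\infty$.
\end{proof}

\end{document}
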